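\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vL}{\varLambda}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mc}{m_{\mathsf{c}}}

\begin{document}

\title[Spectral multiplicity and diffraction]
{Spectral multiplicity and diffraction \\[2mm]
for interval exchanges and translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The spectral multiplicity of an aperiodic exchange of $d$ intervals
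  is at most $d-1$, by an argument that goes back to Oseledets.
  Almost every exchange has simple spectrum, but the generic results
  leave open which multiplicities can occur for a given number of
  intervals, or on a surface of given genus.

  Here, we determine the largest possible multiplicity of the
  continuous spectrum. It is $\lfloor (d-1)/2 \rfloor$ for exchanges
  of $d$ intervals, and $g-1$ for translation flows in genus $g$. In
  particular, every ergodic exchange of three or four intervals, and
  every ergodic translation flow in genus two, has simple spectrum.
  The proof identifies the multiplicity with the rank of a matrix of
  diffraction measures, and bounds this rank by means of a signed area
  that is forced to vanish.
\end{abstract}

\maketitle

\section{Introduction}

Interval exchange transformations, and the translation flows that
suspend them, are basic examples of dynamical systems of zero entropy.
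They include irrational rotations and the directional flows of rational
billiards; see \cite{MT} for background. Up to unitary equivalence,
their Koopman operators are described by a maximal spectral type and a
multiplicity function. This paper is about the latter.

Oseledets \cite{Os} discovered that an aperiodic exchange has finite
spectral multiplicity, and gave an ergodic example whose spectrum is
not simple. For $d$ intervals, the general bound is $d-1$; compare the
surveys \cite{KT,KL}. Robinson \cite{Rob} realised every finite
maximal multiplicity, and Ageev \cite{Ag} many sets of multiplicities,
by exchanges of sufficiently many intervals. In the other direction,
Katok and Stepin \cite{KS} obtained simple spectrum for well
approximable exchanges of three intervals, and Veech \cite{V84} proved
it for almost every exchange with an irreducible permutation. These
results rest on good periodic approximations, which are not available
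for, say, the flows along the foliations of a pseudo-Anosov map.

More is known about the eigenvalue $1$, whose multiplicity counts the
ergodic components. Katok \cite{Ka} and Veech \cite{V78} showed that
the invariant measures span an isotropic subspace for the intersection
form of the surface. A minimal exchange therefore has at most $d/2$
ergodic measures, and a minimal flow in genus $g$ has at most $g$. This
raises the problem of finding the true bound for the rest of the
spectrum. To our knowledge, the bound $d-1$ has not been improved in
general, and it was undecided whether an ergodic exchange of three
intervals, or an ergodic flow in genus two, can have multiple spectrum.

Our approach comes from diffraction theory. Baake, Lenz and van Enter
\cite{BLvE}, building on Dworkin's argument \cite{Dw}, showed that the
dynamical spectrum of a system of finite local complexity can be
recovered from the diffraction measures of its \emph{locator sets},
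which record where a given pattern occurs. For an interval exchange,
the locator sets are the sets of visiting times of subintervals. If one
keeps their mixed diffraction measures as well, one recovers the
multiplicities as ranks of matrices; compare \cite{Q} for the case of
substitutions.

The additional structure in our situation is that the locator sets of
the intervals $[0,x)$ form a continuous family. At a fixed frequency,
their scattering amplitudes describe a path in the complex plane. The
exchange cuts this path into $d$ pieces, rotates them, and reassembles
them into the same path. We show that, as a result, a certain polygon
has signed area zero, and this halves the possible rank. The Hermitian
area form is familiar from \cite{Th}, and it is a twisted version of
the form used in \cite{Ka,V78}. Twisted cohomology and twisted cocycles
were brought into the spectral theory of translation flows by Forni
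\cite{Fo} and by Bufetov and Solomyak \cite{BS}, and invariant forms
for these cocycles were studied by Rajabzadeh and Safaee \cite{RS}. Our
argument uses no renormalisation, and hence needs no Diophantine or
genericity assumption.

After some preliminaries in Section~\ref{sec:prelim}, we prove the bound
$\lfloor (d-1)/2\rfloor$ for interval exchanges in
Section~\ref{sec:iet}, and the bound $g-1$ for translation flows in
Section~\ref{sec:flows}. Section~\ref{sec:sharp} shows that they are
attained for every $d$ and every $g$. The Appendix discusses what
remains open when one maximises over ergodic systems only.

\section{Terminology and background}\label{sec:prelim}

Consider a unitary representation of $\ZZ$ or $\RR$ on a separable
Hilbert space $\cH$, with an inner product that is linear in the second
argument. Let $\cH_{\mathsf{c}}$ be the orthogonal complement of the
eigenvectors. By the spectral theorem,
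\[
   \cH_{\mathsf{c}} \, \simeq \int^{\oplus} H_z \dd\sigma(z),
\]
where $\sigma$ is a finite measure without atoms on the dual group,
which is $\SSS^1$ or $\RR$, and $(H_z)$ is a measurable field of closed
subspaces of $\ell^2$. The generator of $\ZZ$ acts on $H_z$ as
multiplication by $z$, while $t\in\RR$ acts as multiplication by
$e^{2\pi\ii zt}$. We allow $H_z=\{0\}$, so that several representations
can be decomposed over the same $\sigma$. The phrase `almost every $z$'
always refers to $\sigma$. For $f\in\cH$, we write $f_z\in H_z$ for the
fibres of its projection to $\cH_{\mathsf{c}}$.

The function $m(z)=\dim H_z$ is the \emph{multiplicity function} of the
continuous spectrum, and $\mc$ denotes its essential supremum. Since
the eigenvalues of an ergodic system are simple, such a system has
simple spectrum if and only if $\mc\le 1$.

We use the following standard fact. If the translates of countably many
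vectors $f^{(n)}$ are total in $\cH$, then the fibres $f^{(n)}_z$ are
total in $H_z$ for almost every $z$. Indeed, the projections onto the
orthogonal complements of their spans define an operator that commutes
with the representation and annihilates every $f^{(n)}$, and which
therefore vanishes. \smallskip

Let $0=\beta_0<\beta_1<\dots<\beta_d=1$, and put $I=[0,1)$ and
$I_i=[\beta_{i-1},\beta_i)$. An \emph{exchange} of these $d$ intervals
is a bijection $T$ of $I$ that is a translation on each $I_i$. There
are then points $0=\gamma_0<\dots<\gamma_d=1$ and a permutation $\pi$
with $TI_i=[\gamma_{\pi(i)-1},\gamma_{\pi(i)})$. We write $T_i$ for the
extension of this translation to $\overline{I_i}$. We do not require
$\pi$ to be irreducible, or $T$ to be discontinuous at each $\beta_i$.
The exchange is \emph{aperiodic} if it has no periodic point. Unless
stated otherwise, $I$ carries Lebesgue measure.

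For an interval $J\subset I$, the \emph{locator set} of $J$ along the
orbit of $x$ is
\[
    \vL_J(x) \, = \, \{ n\in\ZZ \mid T^n x\in J \}.
\]
When $J$ is a cylinder of the natural coding, these sets form a derived
factor in the sense of \cite{BLvE}. The pair correlation of $\vL_J$ and
$\vL_{J'}$ at distance $n$, averaged over $x$, equals
$\langle 1_J \,|\, 1_{J'}\circ T^n\rangle$. The corresponding
diffraction measure $\widehat{\gamma}^{}_{J,J'}$, viewed on $\SSS^1$,
is thus the mixed spectral measure of $1_J$ and $1_{J'}$. Its
continuous part has the density
$\langle (1_J)_z \,|\, (1_{J'})_z\rangle$ with respect to $\sigma$. We
call $(\widehat{\gamma}^{}_{I_i,I_j})^{}_{1\le i,j\le d}$ the
\emph{diffraction matrix} of $T$, and denote the density of its
continuous part by $D(z)$. As a Gram matrix, $D(z)$ has rank equal to
the dimension of the span of the $(1_{I_i})_z$.

Finally, we need the finite sets
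\begin{equation}\label{eq:Pn}
   P_n \, = \, \{ T^{-j}\beta_i \mid 0\le i<d,\; 0\le j\le n\}
   \cup\{1\}
\end{equation}
and the following well-known property.

\begin{lemma}\label{lem:mesh}
  If\/ $T$ is aperiodic, the largest gap\/ $\delta_n$ between
  consecutive points of\/ $P_n$ tends to\/ $0$.
\end{lemma}
\begin{proof}
  Otherwise, there is a maximal open interval $J\subset I$ that avoids
  all $P_n$. Then, $T$ is a translation on $J$, and $TJ$ again avoids
  all $P_n$. By induction, the same holds for every $T^jJ$. By
  recurrence, $T^jJ$ meets $J$ for some $j\ge1$. Maximality gives
  $T^jJ=J$, so that $T^j$ is the identity on $J$, which is a
  contradiction.
\end{proof}

\section{The case of interval exchanges}\label{sec:iet}

Let $T$ be an aperiodic exchange of $d$ intervals. It costs nothing to
include a weight $u\colon I\longrightarrow\SSS^1$ with a constant value
$u_i$ on each $I_i$. We thus consider the unitary operator
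\begin{equation}\label{eq:weighted}
    Vf \, = \, u\cdot (f\circ T)
\end{equation}
on $L^2(I)$, which is the Koopman operator when $u=1$. For
$x\in[0,1]$, let $F(x)$ be the projection of $1_{[0,x)}$ to
$\cH_{\mathsf{c}}$, with fibres $F_z(x)$, and put
$\omega_i(z)=u_i\overline{z}$. These data have the following four
properties.
\begin{enumerate}
\item[(F1)] One has $F(0)=0$ and $\|F(x)-F(y)\|^2\le|x-y|$.
\item[(F2)] The $\omega_i$ are measurable functions of modulus $1$,
  and $F(T_ix)-F(T_iy)=\omega_i\cdot\bigl(F(x)-F(y)\bigr)$ holds for
  all $x,y\in\overline{I_i}$.
\item[(F3)] For almost every $z$, the vectors $F_z(q)$ with
  $q\in\QQ\cap I$ are total in $H_z$.
\item[(F4)] For almost every $z$, no non-zero $\varphi\in L^2(I)$
  satisfies $\varphi\circ T=\omega_i(z)\,\varphi$ almost everywhere on
  $I_i$ for all $i$.
\end{enumerate}
Here, (F1) is clear, and (F2) follows from $V1_{TJ}=u_i1_J$ for
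$J\subset I_i$. Property (F3) holds because the functions $1_{[0,q)}$
are total in $L^2(I)$. A solution $\varphi$ as in (F4) satisfies
$V\overline{\varphi}=z\overline{\varphi}$. Since $V$ has only countably
many eigenvalues and $\sigma$ has no atoms, (F4) holds as well.

Up to and including Proposition~\ref{prop:main}, we use nothing but
(F1)--(F4) and the aperiodicity of $T$. This will allow us to apply the
results to flows later on. \smallskip

We begin with some linear algebra, for a fixed
$\omega\in(\SSS^1)^d$. Regard $\beta_0,\dots,\beta_d$ and
$\gamma_0,\dots,\gamma_d$ as formal \emph{nodes}, subject only to the
identifications $\beta_0=\gamma_0$ and $\beta_d=\gamma_d$. For each
$i$, draw the two links
\[
   \beta_{i-1}\longrightarrow\gamma_{\pi(i)-1}
   \quad\text{and}\quad
   \beta_{i}\longrightarrow\gamma_{\pi(i)},
\]
both with weight $\omega_i$. Each node has degree $2$, so the resulting
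graph is a disjoint union of cycles. The \emph{holonomy} of a cycle is
the product of its weights, where links that are traversed backwards
contribute their inverses. Let $s(\omega)$ be the number of cycles with
holonomy $1$.

Let $\cV$ be the space of complex functions $p$ on the nodes such that
\[
   p(\gamma_{\pi(i)})-p(\gamma_{\pi(i)-1}) \, = \,
   \omega_i\bigl(p(\beta_i)-p(\beta_{i-1})\bigr)
   \quad\text{for all } i .
\]
Define linear maps $v,c\colon\cV\longrightarrow\CC^d$ by
\begin{align*}
   v_i(p) \, &= \, p(\beta_i)-p(\beta_{i-1}),\\
   c_i(p) \, &= \, \overline{\omega_i}\,p(\gamma_{\pi(i)-1})-p(\beta_{i-1})
   \, = \, \overline{\omega_i}\,p(\gamma_{\pi(i)})-p(\beta_{i}),
\end{align*}
and put
\[
    B(p,p') \, = \, \sum_{i=1}^{d}\overline{c_i(p)}\,v_i(p').
\]
One may think of $p$ as a closed polygon with $2d$ sides, of which $d$
are rotated copies of the other $d$. Up to a sign, $B(p,p)$ is then
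$2\ii$ times its signed area.

\begin{lemma}\label{lem:algebra}
  Let\/ $W\subset\cV$ be a subspace that contains the constants.
  If\/ $c$ is injective on\/ $W$ and\/ $B$ vanishes on\/ $W\times W$,
  one has\/ $2(\dim W-1)\le d-1-s(\omega)$.
\end{lemma}
\begin{proof}
  For $p,p'\in\cV$, the increments of $\overline{p}\,p'$ along
  $\beta_0,\dots,\beta_d$ and along $\gamma_0,\dots,\gamma_d$ have the
  same sum. Insert
  $p(\gamma_{\pi(i)})=\omega_i\bigl(p(\beta_i)+c_i(p)\bigr)$ and
  $p(\gamma_{\pi(i)-1})=\omega_i\bigl(p(\beta_{i-1})+c_i(p)\bigr)$, as
  well as the same relations for $p'$. Subtracting the two sums gives
  \begin{equation}\label{eq:skew}
     B(p,p')+\overline{B(p',p)} \, = \, 0 .
  \end{equation}

  The kernel $K$ of $c$ consists of the functions on the nodes that are
  multiplied by the weight along each link. A cycle supports a
  non-zero function of this kind precisely when its holonomy is $1$,
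  and the function is then unique up to a scalar. Hence,
  $\dim K=s(\omega)$. Since $B$ vanishes on $K\times\cV$, it also
  vanishes on $\cV\times K$, by Eq.~\eqref{eq:skew}.

  Consequently, $c(W)$ and $v(W+K)$ are orthogonal subspaces of
  $\CC^d$. The first has dimension $\dim W$. As $W\cap K=\{0\}$ and the
  kernel of $v$ consists of the constants, the second has dimension
  $\dim W+s(\omega)-1$. The two dimensions add up to at most $d$.
\end{proof}

Let us now produce such a subspace from the fibre $H_z$. We first fix a
jointly measurable version of $(x,z)\mapsto F_z(x)$, namely the limit of
$F_z\bigl(4^{-n}\lfloor4^nx\rfloor\bigr)$ where it exists, and $0$
elsewhere. By (F1), the errors have summable norms, so this represents
$F(x)$ for every $x$. For $\ell\in H_z$ and $a\in\CC$, put
\[
   \varphi^{}_{\ell,a}(x) \, = \, \langle\ell\,|\,F_z(x)\rangle+a ,
\]
and let $p^{}_{\ell,a}$ be the function on the nodes obtained by
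evaluating $\varphi^{}_{\ell,a}$.

By (F1), (F2) and Fubini's theorem, the following holds for almost
every $z$, with $\omega=\omega(z)$, and simultaneously for all $\ell$
and $a$. One has $\varphi^{}_{\ell,a}\in L^2(I)$ and
$p^{}_{\ell,a}\in\cV$, and
\begin{equation}\label{eq:affine}
   \varphi^{}_{\ell,a}(T_ix) \, = \,
   \omega_i\bigl(\varphi^{}_{\ell,a}(x)+c_i(p^{}_{\ell,a})\bigr)
\end{equation}
is satisfied for Lebesgue-almost every $x\in\overline{I_i}$, as well as
for every $x\in\overline{I_i}\cap\bigcup_nP_n$.

\begin{lemma}\label{lem:injective}
  For almost every\/ $z$, the relation\/ $c(p^{}_{\ell,a})=0$
  implies\/ $\ell=0$ and\/ $a=0$.
\end{lemma}
\begin{proof}
  For $q\in\QQ\cap I$, the average of $F$ over $[q,q+4^{-n}]$ differs
  from $F(q)$ by at most $2^{-n}$ in norm. So, for almost every $z$ and
  all such $q$, the corresponding averages of $F_z$ converge to
  $F_z(q)$. Fix such a $z$ for which (F3), (F4) and
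  Eq.~\eqref{eq:affine} hold as well.

  If $c(p^{}_{\ell,a})=0$, Eq.~\eqref{eq:affine} and (F4) show that
  $\varphi^{}_{\ell,a}$ vanishes almost everywhere. Passing to the
  limit of the averages, we get $\varphi^{}_{\ell,a}(q)=0$ for all
  $q\in\QQ\cap I$. The choice $q=0$ gives $a=0$, and (F3) then gives
  $\ell=0$.
\end{proof}

The next lemma is the main step. The paths $\varphi^{}_{\ell,a}$ may be
too rough to enclose an area, so we work with Riemann sums over
partitions that are almost invariant under $T$. Only a bounded number
of terms will have to be estimated.

\begin{lemma}\label{lem:isotropic}
  For almost every\/ $z$, one has\/
  $B(p^{}_{\ell,a},p^{}_{\ell',a'})=0$ for all\/ $\ell,\ell'\in H_z$
  and all\/ $a,a'\in\CC$.
\end{lemma}
\begin{proof}
  Write $\varphi,\varphi'$ and $p,p'$ for the functions in question.
  For a finite set $P=\{0=x_0<x_1<\dots<x_N=1\}$, define
  \[
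     R(P) \, = \, \sum_{j=1}^{N}\overline{\varphi(x_{j-1})}\,
     \bigl(\varphi'(x_j)-\varphi'(x_{j-1})\bigr).
  \]
  If a new point $x$ is inserted between neighbours $x^-<x^+$ of $P$,
  this sum changes by
  \begin{equation}\label{eq:insert}
     \overline{\bigl(\varphi(x)-\varphi(x^-)\bigr)}\,
     \bigl(\varphi'(x^+)-\varphi'(x)\bigr).
  \end{equation}

  For $n\ge1$, let $P_n$ be as in Eq.~\eqref{eq:Pn}, and put
  $P_n^*=T(P_n\setminus\{1\})\cup\{1\}$. The set $P_n$ contains all
  $\beta_i$, and the pairs of consecutive points of $P_n^*$ are
  precisely the pairs $(T_ix,T_iy)$, where $x<y$ are consecutive points
  of $P_n\cap\overline{I_i}$. By Eq.~\eqref{eq:affine} and
  $|\omega_i|=1$, such a pair contributes
  $\overline{(\varphi(x)+c_i(p))}\,(\varphi'(y)-\varphi'(x))$ to
  $R(P_n^*)$. Summation gives the exact identity
  \[
      R(P_n^*)-R(P_n) \, = \, \sum_{i=1}^{d}\overline{c_i(p)}\,v_i(p')
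      \, = \, B(p,p').
  \]

  On the other hand, each of $P_n$ and $P_n^*$ arises from $P_{n-1}$ by
  inserting at most $d$ points. Insert them one at a time. By
  Eq.~\eqref{eq:insert},
  \[
     |B(p,p')| \, \le \, \|\ell\|\,\|\ell'\|\,\varepsilon_n(z),
     \quad\text{with}\quad
     \varepsilon_n(z) \, = \sum
     \|F_z(x)-F_z(x^-)\|\,\|F_z(x^+)-F_z(x)\| .
  \]
  The sum runs over at most $2d$ triples $x^-<x<x^+$, which satisfy
  $x^+-x^-\le\delta_{n-1}$ and do not depend on $z$, $\ell$ or $\ell'$.
  The Cauchy--Schwarz inequality and (F1) give
  $\int\varepsilon_n\dd\sigma\le2d\,\delta_{n-1}$, which tends to $0$
  by Lemma~\ref{lem:mesh}. By Fatou's lemma,
  $\liminf_n\varepsilon_n(z)=0$ for almost every $z$, and the claim
  follows.
\end{proof}

\begin{prop}\label{prop:main}
  Let\/ $T$ be an aperiodic exchange of\/ $d$ intervals, and let\/ $F$
  and\/ $\omega$ satisfy\/ {\rm (F1)--(F4)}. Then, for almost every\/
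  $z$, the space\/ $H_z$ is spanned by the\/ $d$ vectors\/
  $F_z(\beta_i)-F_z(\beta_{i-1})$, and
  \[
      2\dim H_z \, \le \, d-1-s\bigl(\omega(z)\bigr).
  \]
\end{prop}
\begin{proof}
  Let $W=\{p^{}_{\ell,a}\mid\ell\in H_z,\,a\in\CC\}$, which is a
  subspace of $\cV$ that contains the constants. By
  Lemma~\ref{lem:injective}, $c$ is injective on $W$, and
  $\dim W=\dim H_z+1$. The inequality now follows from
  Lemmas~\ref{lem:isotropic} and \ref{lem:algebra}.

  If $\ell$ is orthogonal to the $d$ vectors, one has
  $v(p^{}_{\ell,0})=0$. So, $p^{}_{\ell,0}$ is constant, and it
  vanishes at $\beta_0$. Lemma~\ref{lem:injective} then gives $\ell=0$.
\end{proof}

We can now state the result for interval exchanges.

\begin{theorem}\label{thm:iet}
  Let\/ $T$ be an exchange of\/ $d$ intervals. Then, the following
  properties hold.
  \begin{enumerate}
  \item For every\/ $T$-invariant Borel probability measure, the
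    Koopman operator satisfies\/ $\mc\le\lfloor(d-1)/2\rfloor$.
  \item If\/ $T$ is aperiodic, the same bound holds for every weighted
    operator as in Eq.~\eqref{eq:weighted}.
  \item If\/ $T$ is aperiodic, the diffraction matrix determines the
    continuous spectrum of its Koopman operator on\/ $L^2(I)$, with\/
    $m(z)=\operatorname{rank}D(z)$ for almost every\/ $z$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Claims (2) and (3) follow from Proposition~\ref{prop:main}, because
  $F_z(\beta_i)-F_z(\beta_{i-1})=(1_{I_i})_z$.

  For (1), let $\mu$ be invariant. The periodic points only contribute
  eigenvalues, so we may assume that they form a $\mu$-null set. Then,
  $\mu$ has no atoms, and $h(x)=\mu\bigl([0,x)\bigr)$ defines an
  isomorphism from $(I,\mu)$ to $I$ with Lebesgue measure. By
  invariance, $h(Tx)-h(x)$ is constant on each $I_i$. Thus, $h$
  conjugates $T$ to an exchange of at most $d$ intervals whose periodic
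  points form a null set. Since a periodic point of an exchange lies in
  an interval of periodic points, this exchange is aperiodic, and (2)
  applies.
\end{proof}

\begin{coro}\label{coro:iet}
  The following statements hold.
  \begin{enumerate}
  \item An exchange of at most four intervals has simple spectrum with
    respect to each of its ergodic measures. For two distinct ergodic
    measures, the continuous parts of the maximal spectral types are
    mutually singular.
  \item Let\/ $\alpha$ be irrational, and let\/
    $u\colon\RR/\ZZ\longrightarrow\SSS^1$ be a step function with\/
    $n\ge2$ discontinuities. Then, the operator\/
    $f\mapsto u\cdot f(\,\cdot+\alpha)$ has spectral multiplicity at
    most\/ $\lfloor n/2\rfloor$.
  \end{enumerate}
\end{coro}
\begin{proof}
  For (1), apply Theorem~\ref{thm:iet} to each ergodic measure, and to
  the average of two of them. For (2), place one discontinuity at $0$.
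  The rotation is then an exchange of at most $n+1$ intervals on which
  $u$ is constant, so that $\mc\le\lfloor n/2\rfloor$. Eigenvalues are
  simple, because the rotation is ergodic.
\end{proof}

\begin{remark}
  The second half of part (1) applies to Keane's non-uniquely ergodic
  exchanges of four intervals \cite{Ke}. Their two ergodic measures can
  only be isomorphic if both have pure point spectrum. Part (2), with
  $n=2$, shows that Veech's two-point extensions \cite{V69}
  \[
     (x,\epsilon) \, \longmapsto \,
     \bigl(x+\alpha,\,\epsilon+1_{[0,\beta)}(x)\bigr)
  \]
  on $\RR/\ZZ\times\ZZ/2\ZZ$ have simple spectrum whenever they are
  ergodic.
\end{remark}

\section{Translation flows}\label{sec:flows}

Let $T$ again be an aperiodic exchange, and let $r$ be a roof function
with a constant value $r_i>0$ on each $I_i$. The special flow
$(\tau_t)$ moves upwards with unit speed in
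$X=\{(x,t)\mid x\in I,\ 0\le t<r(x)\}$, where $(x,r(x))$ is identified
with $(Tx,0)$. We equip $X$ with Lebesgue measure, put
$U_tf=f\circ\tau_t$, and denote the frequency by $k\in\RR$.

The locator sets are now the uniformly discrete sets
\[
   \vL_J(y) \, = \, \{t\in\RR\mid\tau_ty\in J\times\{0\}\},
   \quad\text{with } y\in X .
\]
To obtain functions on $X$, we regularise their Dirac combs as in
\cite{BLvE}. For $\chi\in C_{\mathsf{c}}(\RR)$, put
\[
    N_{J,\chi}(y) \, = \sum_{t\in\vL_J(y)}\chi(-t).
\]
One has $U_tN_{J,\chi}=N_{J,\chi(\,\cdot\,+t)}$. By Dworkin's argument,
the mixed spectral measure of $N_{J,\chi}$ and $N_{J',\chi}$ is
$|\widehat{\chi}|^2\,\widehat{\gamma}^{}_{J,J'}$, where
$\widehat{\gamma}^{}_{J,J'}$ is the Fourier transform of the averaged
pair correlation of the two locator sets and
$\widehat{\chi}(k)=\int e^{-2\pi\ii kt}\chi(t)\dd t$; see
\cite{Dw,BLvE}. This defines the diffraction matrix and the density
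$D(k)$ as before.

\begin{prop}\label{prop:special}
  For the special flow over an aperiodic exchange of\/ $d$ intervals
  with roof values\/ $r_1,\dots,r_d$, put\/
  $\omega_i(k)=e^{-2\pi\ii kr_i}$. Then, for almost every\/ $k$, one
  has\/ $m(k)=\operatorname{rank}D(k)$ and\/
  $2\,m(k)\le d-1-s\bigl(\omega(k)\bigr)$.
\end{prop}
\begin{proof}
  Fix $\psi\in C_{\mathsf{c}}(\RR)$ with support in $(0,\min_ir_i)$ and
  $\|\psi\|_2=1$. Let $F(x)$ be the projection of $N_{[0,x),\psi}$ to
  $\cH_{\mathsf{c}}$. We verify (F1)--(F4).

  Since $N_{J,\psi}(x,t)=1_J(x)\psi(t)$, one has
  $\|N_{J,\psi}\|^2=|J|$, which gives (F1). For $J\subset I_i$, the
  relation $\vL_{TJ}=\vL_J+r_i$ implies
  $N_{TJ,\psi}=U_{-r_i}N_{J,\psi}$, which gives (F2).

  For any $\chi\in C_{\mathsf{c}}(\RR)$, we have
  \[
     \int\chi(t)\,U_{-t}N_{J,\psi}\dd t \, = \, N_{J,\chi*\psi}
     \, = \int\psi(t)\,U_{-t}N_{J,\chi}\dd t ,
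  \]
  and hence $\widehat{\chi}(k)\,(N_{J,\psi})_k=
  \widehat{\psi}(k)\,(N_{J,\chi})_k$ almost everywhere. The zeros of
  the entire function $\widehat{\psi}$ form a $\sigma$-null set. So,
  $(N_{J,\chi})_k$ is a multiple of $(N_{J,\psi})_k$. By (F1), the
  latter lies in the closed span of the $F_k(q)$ with $q\in\QQ\cap I$,
  for each $J$ and almost every $k$. If $J\subset I_i$ and $\chi$ is
  supported in $(0,r_i)$, one has $N_{J,\chi}(x,t)=1_J(x)\chi(t)$.
  Countably many of these functions are total in $L^2(X)$, which proves
  (F3).

  Finally, a solution $\varphi$ as in (F4) yields the eigenfunction
  $(x,t)\mapsto e^{2\pi\ii kt}\,\overline{\varphi(x)}$ of the flow, with
  frequency $k$. This can only happen for countably many $k$.

  Both claims now follow from Proposition~\ref{prop:main}, as the Gram
  matrix of the vectors $F_k(\beta_i)-F_k(\beta_{i-1})$ is
  $|\widehat{\psi}(k)|^2D(k)$.
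\end{proof}

A \emph{translation surface} is a compact connected Riemann surface $S$
with a non-zero holomorphic $1$-form, locally written as
$\mathrm{d}x+\ii\,\mathrm{d}y$ away from its zeros. The straight-line
flow in any direction preserves the area. After a rotation, we may
assume that the direction is vertical.

We recall the standard structure theorem; see \cite[Sec.~1]{MT}. The
finitely many vertical saddle connections cut $S$ into finitely many
invariant open sets, each of which is a cylinder of closed orbits or a
minimal component. The first-return map to a horizontal segment inside
a minimal component is an aperiodic interval exchange, with constant
return time on each interval. Up to null sets, the flow on the
component is the corresponding special flow.

\begin{theorem}\label{thm:flow}
  For every translation surface of genus\/ $g$ and every direction, the
  straight-line flow satisfies\/ $\mc\le g-1$.
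\end{theorem}
\begin{proof}
  Cylinders only contribute eigenvalues, so we may assume that there is
  a minimal component. In the $j$th minimal component, choose a
  horizontal segment $J_j$, whose return map exchanges $d_j$ intervals.
  For each of these intervals, attach to $J_j$ the orbit segment that
  runs from its midpoint to the first return. Let $S_j$ be a thin
  closed regular neighbourhood of the resulting graph. The $S_j$ are
  disjoint, and $S_j$ is a disc with $d_j$ bands, so that its Euler
  characteristic is $1-d_j$.

  The boundary of $S_j$ consists of the two sides of each band and of
  arcs along $J_j$. The arcs between consecutive bands on the upper and
  lower side of $J_j$, and those around its two ends, correspond to the
  nodes from Section~\ref{sec:iet}. The sides of the bands correspond
  to the links. The boundary circles of $S_j$ are therefore in
  bijection with the cycles of links. Since $J_j$ is horizontal, the
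  integral of $\mathrm{d}y$ along such a circle $C$ is the signed sum
  of the return times of its links. The holonomy of the cycle for
  $\omega(k)$ is thus $\exp\bigl(-2\pi\ii k\int_C\mathrm{d}y\bigr)$.

  Let $S'$ be the closure of $S\setminus\bigcup_jS_j$, and let $b_j$ be
  the number of boundary circles of $S_j$ that bound a disc component
  of $S'$. As $\mathrm{d}y$ is a closed form on $S$, each of these
  circles has holonomy $1$, for every $k$. Decompose all minimal
  components over a common measure $\sigma$, and let $m_j$ be their
  multiplicity functions. Proposition~\ref{prop:special} gives
  $2\,m_j(k)\le d_j-1-b_j$ for almost every $k$.

  Every component of $S'$ has non-empty boundary. Its Euler
  characteristic is thus $1$ if it is a disc, and at most $0$
  otherwise. Consequently, $2-2g\le\sum_j(1-d_j)+\sum_jb_j$, and
  \[
     2\,m(k) \, = \, 2\sum_jm_j(k) \, \le \, \sum_j(d_j-1-b_j)
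     \, \le \, 2g-2 . \qedhere
  \]
\end{proof}

\begin{coro}\label{coro:two}
  Every ergodic straight-line flow on a translation surface of genus
  two has simple spectrum. \qed
\end{coro}

This covers all ergodic directions of the billiard in an
$\mathsf{L}$-shaped table, as well as the flows along the foliations of
all pseudo-Anosov maps in genus two whose foliations are orientable.

\section{Extremal examples}\label{sec:sharp}

The $n$th power of an exchange of three intervals is an exchange of at
most $2n+1$ intervals. To attain our bounds, it therefore suffices to
find an exchange of three intervals with continuous spectrum whose
$n$th power splits into $n$ isomorphic pieces. Eigenvalues of this kind
are known from \cite{FHZ,GP}, and the technique goes back to
\cite{KS,V69}. We include a proof of the precise statement we need.

\begin{lemma}\label{lem:roots}
  For each\/ $n\ge1$, there is an exchange of at most three intervals
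  that is ergodic for Lebesgue measure, and whose eigenvalues are
  precisely the\/ $n$th roots of unity.
\end{lemma}
\begin{proof}
  Let $R$ be the rotation of $\RR/\ZZ$ by an irrational $\alpha$ whose
  continued fraction denominators satisfy $q_{j+1}\ge2^jq_j$. Put
  $\theta_j=\|q_j\alpha\|$, the distance to the nearest integer. Recall
  that $(q_{j+1}+q_j)^{-1}<\theta_j<q_{j+1}^{-1}$, that
  $\|t\alpha\|\ge\theta_j$ for $0<t<q_{j+1}$, and that
  $q_j\alpha\equiv\theta_j \bmod 1$ for even $j$.

  Let $j$ and $j'$ run through the even integers from some large $j_0$
  on, and define
  \[
     L_j \, = \, n\sum_{j'<j}\theta_{j'},\qquad
     N_j \, = \, n\sum_{j'<j}q_{j'},\qquad
     L \, = \lim_{j\to\infty}L_j \, < \, 1 .
  \]
  Then, $L_j\equiv N_j\alpha \bmod 1$ and $N_j/q_j\to0$. Let $T$ be the
  first-return map of $R$ to $[0,L)$. Up to a rescaling, this is an
  ergodic exchange of at most three intervals. Put $h=1_{[0,L)}$. A
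  number $\lambda\in\SSS^1$ is an eigenvalue of $T$ if and only if
  \begin{equation}\label{eq:cob}
       f\circ R \, = \, \lambda^{h}f
  \end{equation}
  has a measurable solution $f$ of modulus $1$. Indeed, a solution
  restricts to an eigenfunction, and an eigenfunction extends to a
  solution when each point is given the value at the first point of its
  forward orbit in $[0,L)$.

  With $A_j=[L_j,L_j+\theta_j)$, the interval $[L_j,L_{j+2})$ is the
  disjoint union of the arcs $R^{lq_j}A_j$ for $0\le l<n$. By
  telescoping,
  \begin{equation}\label{eq:Gj}
     1_{[L_j,L_{j+2})} \, = \, n\,1_{A_j}+G_j-G_j\circ R,
     \quad\text{with}\quad
     G_j \, = \sum_{l=0}^{n-1}\,\sum_{i=1}^{lq_j}1_{R^iA_j} .
  \end{equation}
  Since $\int G_j\le n^2q_j\theta_j\le n^22^{-j}$, the integer-valued
  function $G=\sum_jG_j$ is finite almost everywhere, and
  $h\equiv G-G\circ R \bmod n$. If $\lambda^n=1$, the function
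  $f=\lambda^{-G}$ thus solves Eq.~\eqref{eq:cob}.

  Conversely, assume that Eq.~\eqref{eq:cob} has a solution. Let $t_j$
  be the largest multiple of $q_j$ with $t_j\theta_j\le\frac12$. Then,
  $t_j<q_{j+1}$, $t_j\theta_j\to\frac12$ and $\|t_j\alpha\|\le1/q_j$.
  Write $\varSigma_j\phi=\sum_{0\le i<t_j}\phi\circ R^i$. Since
  $f\circ R^{t_j}\to f$ in $L^2$, we see that
  $\lambda^{\varSigma_jh}\to1$ in measure. By Eq.~\eqref{eq:Gj},
  \[
     \varSigma_jh \, = \, \varSigma_j1_{[0,L_j)}+n\,\varSigma_j1_{A_j}
     +\bigl(G_j-G_j\circ R^{t_j}\bigr)+\varSigma_j1_{[L_{j+2},L)} .
  \]
  The last two terms vanish outside a set of measure at most
  $2n^22^{-j}+2nq_{j+1}/q_{j+3}$, which tends to $0$. As $t_j<q_{j+1}$,
  the sum $\varSigma_j1_{A_j}$ is the characteristic function of a set
  of measure $t_j\theta_j$. For the first term, use
  $1_{[0,L_j)}(x)=L_j+\{x-N_j\alpha\}-\{x\}$, with $\{\cdot\}$ the
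  fractional part, to get
  \[
     \varSigma_j1_{[0,L_j)}(x) \, = \, t_jL_j+\sum_{i=1}^{N_j}
     \bigl(\{x-i\alpha\}-\{x-i\alpha+t_j\alpha\}\bigr).
  \]
  Each summand is constant outside an arc of length $\|t_j\alpha\|$.
  The first term thus equals a fixed integer $M_j$ outside a set of
  measure at most $N_j/q_j$.

  Altogether, $\varSigma_jh$ takes each of the values $M_j$ and $M_j+n$
  on a set whose measure tends to $\frac12$. So, $\lambda^{M_j}$ and
  $\lambda^{M_j+n}$ both tend to $1$, which forces $\lambda^n=1$.
\end{proof}

Our findings now combine into the following result.

\begin{theorem}\label{thm:sharp}
  Let\/ $d\ge1$ and\/ $g\ge1$.
  \begin{enumerate}
  \item The largest value of\/ $\mc$ among all exchanges of at most\/
    $d$ intervals, with Lebesgue measure, is\/ $\lfloor(d-1)/2\rfloor$.
  \item The largest value of\/ $\mc$ among all straight-line flows on
    translation surfaces of genus\/ $g$ is\/ $g-1$.
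  \end{enumerate}
\end{theorem}
\begin{proof}
  The upper bounds are Theorems~\ref{thm:iet} and \ref{thm:flow}, so
  there is nothing left to prove for $d\le2$ or $g=1$. Let $n\ge1$, and
  let $T$ be as in Lemma~\ref{lem:roots}. It has only $n$ eigenvalues,
  all of them simple. So, $T$ has a continuous spectral component, and
  hence so does $T^n$. The level sets of an eigenfunction for
  $e^{2\pi\ii/n}$ are $n$ sets that are cyclically permuted by $T$. The
  restrictions of $T^n$ to these sets are isomorphic via $T$, so that
  $T^n$ has $\mc\ge n$. As $T^n$ exchanges at most $2n+1$ intervals,
  the choice $n=\lfloor(d-1)/2\rfloor$ proves (1).

  For (2), take the unit square, identify its vertical sides, and glue
  the top to the bottom by $T^n$. This gives a translation surface with
  one face, at most $2n+2$ edges and at least one vertex, whose genus
  is therefore at most $n+1$. Its vertical flow is the special flow
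  over $T^n$ with roof $1$. It consists of $n$ isomorphic pieces, and
  it does not have pure point spectrum, because its time-one map has
  $T^n$ as a factor. Hence, $\mc\ge n$. By Theorem~\ref{thm:flow}, the
  genus is exactly $n+1$.
\end{proof}

\section{Appendix:\ Ergodic flows with multiple spectrum}

The examples of Theorem~\ref{thm:sharp} are not ergodic for $n\ge2$.
Ergodic examples with multiple spectrum can be obtained from
non-Abelian symmetries, which is the mechanism of \cite{Os,Rob}. Let us
see what it gives in terms of the genus.

For an odd prime $p$, let $G$ be the group of affine bijections of the
field with $p$ elements. It has order $p(p-1)$, is generated by two
elements $a$ and $b$ whose commutator has order $p$, and possesses an
irreducible representation $\rho$ of dimension $p-1$. Take one unit
square for each $w\in G$, and let the squares $wa$ and $wb$ be its right
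and upper neighbours. The resulting translation surface has $p-1$
vertices, so that its genus satisfies $2g-2=(p-1)^2$. As it is
square-tiled, the flow in each direction of irrational slope is
uniquely ergodic, by the Veech dichotomy; see \cite{MT}.

Left multiplication defines an action of $G$ that commutes with the
flow and is free away from the vertices. On the $\rho$-isotypic
component of $L^2$, the Koopman representation is therefore a sum of
$p-1$ copies of a non-zero representation. This component contains no
eigenfunction, since eigenvalues are simple. Hence,
\[
     \sqrt{2g-2} \, = \, p-1 \, \le \, \mc \, \le \, g-1 .
\]
For $p=3$, both sides equal $2$. Thus, Corollary~\ref{coro:two} does
not extend to genus three, and the largest spectral multiplicity of an
\emph{ergodic} translation flow is $1$ in genus two and $2$ in genus
three. We do not know whether ergodic systems attain the bounds of
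Theorem~\ref{thm:sharp} for $g\ge4$ or for $d\ge5$.

\end{document}
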